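\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\Bin}{\operatorname{Bin}}
\newcommand{\Sym}{\operatorname{Sym}}

\begin{document}

\title{The size of rearrangeable networks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the asymptotic size of the smallest rearrangeable network. An acyclic directed graph which joins $n$ inputs to $n$ outputs by vertex-disjoint paths in every prescribed order has at least $9\log_6 n!$ edges, and $(9+o(1))\,n\log_6 n$ edges suffice. The lower bound comes from a sharp inequality: an acyclic graph with $m$ edges realizes at most $6^{m/9}$ permutations. No assumption is made on depth, degrees or layering. We prove this inequality by revealing the paths of a random routing in a random order, once forwards and once backwards, and by accounting locally for the vertices which the routing leaves vacant.
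\end{abstract}

\subjclass[2020]{94C15; 05C35; 05C20; 05D40; 94A17}

\maketitle

\section{Introduction}\label{sec1}

The question of how many switches a telephone exchange needs, if it is to connect $n$ callers to $n$ receivers in an arbitrary order, goes back to C.~Shannon \cite{Sh} in 1950. In graph-theoretic terms, a \emph{network} $G$ is a finite acyclic directed graph with two disjoint lists of $n$ vertices, its inputs and its outputs. A \emph{routing} is a system of $n$ vertex-disjoint directed paths from the inputs to the outputs, and each routing realizes a permutation of $\{1,\dots,n\}$. We write $|G|$ for the number of edges of $G$ and $N(G)$ for the number of permutations realized by its routings. The network is \emph{rearrangeable}, or an \emph{$n$-connector}, when $N(G)=n!$. The problem is to find the least number $f(n)$ of edges of an $n$-connector.

Shannon's counting argument gives $f(n)\geq\log_2 n!$. By iterating the three-stage networks of C.~Clos \cite{Cl}, V.~Bene\v s \cite{Be64,Be65} obtained connectors with $(6+o(1))\,n\log_3 n$ edges, which settled the order of growth of $f(n)$ and left open the constant. N.~Pippenger and L.~Valiant \cite{PV} proved that $3n\log_3 n$ edges are needed already for the cyclic shifts. In 1980 Pippenger \cite{Pi} used Br\'egman's bound for permanents \cite{Br} to show that $f(n)\geq 6n\log_6 n-O(n)$. Up to small refinements of the constant $6$ this is, to our knowledge, the best previous lower bound, whereas the Bene\v s network has about $9.79\,n\log_6 n$ edges. In this paper we close the gap.

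\begin{theorem}\label{mainintro}
Every $n$-connector has at least $9\log_6 n!$ edges, and
\[
f(n)=(9+o(1))\,n\log_6 n\qquad(n\to\infty).
\]
\end{theorem}

The numbers $9$ and $6$ come from the \emph{crossbar} with three inputs and three outputs, that is, the complete bipartite graph $K_{3,3}$. The crossbar $K_{d,d}$ realizes $d!$ permutations with $d^2$ edges, and $(\log d!)/d^2$ is largest for $d=3$.\footnote{Logarithms without a subscript are natural logarithms.} Thus an optimal connector writes permutations in base $6$, with nine edges per digit and almost no redundancy. The main point is that no other arrangement of edges does better.

\begin{theorem}\label{ineqintro}
Every network $G$ satisfies
\begin{equation}\label{ineq}
N(G)\leq 6^{|G|/9}.
\end{equation}
Equality holds for disjoint unions of copies of $K_{3,3}$.
\end{theorem}

When every routing uses every vertex, \eqref{ineq} follows from Br\'egman's theorem. The difficulty lies in the \emph{vacant} vertices, those which a routing does not use, since they offer additional choices to the paths passing near them. The inequality is in fact false for the number of routings: in a chain of complete bipartite layers of widths $3,4,3,4,\dots$, this number is multiplied by $144>6^{24/9}$ for every $24$ edges. There is also very little room for error, as $K_{4,4}$ realizes $24$ permutations while $6^{16/9}<24.2$.

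Our starting point is J.~Radhakrishnan's entropy proof of Br\'egman's theorem \cite{Ra}, in the continuous-time form used by N.~Linial and Z.~Luria \cite{LL}. We attach a random time to each \emph{path} of a random routing, so that the paths meet any given neighbourhood in a random order even when the network has no layers. Three further ingredients are needed. The first is a change of the rule by which the next vertex of a path is predicted. Early paths weight a vertex according to its remaining in-degree, in the spirit of M.~Huber's variant of Br\'egman's bound \cite{Hu}, while late paths simply avoid dead ends. The second is a lower bound for the entropy carried by different routings of the same permutation. The third is a discharging argument on the vacant vertices. A chain of vacant vertices produces an excess of entropy at its beginning and a saving at its end, where it eventually becomes a dead end. After adding the estimates for $G$ and for the reversed network, an excess and a saving occur at each end and can be compared locally.

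The upper bound in Theorem~\ref{mainintro} uses more familiar tools. The Fourier method of P.~Diaconis and M.~Shahshahani \cite{DS} shows that a random sequence of crossbars realizes many permutations. Concentration of measure \cite{Ma,Ta}, superconcentrators \cite{Va} and one step of the Clos construction then supply the missing ones at negligible cost.

In section~\ref{sec2} we bound $\log N(G)$ by a sum of local costs (Proposition~\ref{local}). The costs of occupied vertices are estimated in section~\ref{sec3} and those of vacant vertices in section~\ref{sec4}, where Theorem~\ref{ineqintro} is proved. Section~\ref{sec5} contains the construction and completes the proof of Theorem~\ref{mainintro}. Two elementary numerical lemmas, both of which can be checked with a pocket calculator, are proved in appendices~\ref{secA} and~\ref{secB}.

\section{The entropy of a routing}\label{sec2}

We denote by $d^-(v)$ and $d^+(v)$ the in-degree and the out-degree of a vertex. A vertex is \emph{internal} if it is neither an input nor an output. A network is \emph{reduced} if it has no parallel edges, no edge entering an input or leaving an output, and if every internal vertex satisfies
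\begin{equation}\label{reduced}
d^-\geq2,\qquad d^+\geq2,\qquad d^-+d^+\geq5.
\end{equation}

\begin{lemma}\label{reduce}
For every network $G$ there is a reduced network $G'$ with $|G'|\leq|G|$ and $N(G')\geq N(G)$.
\end{lemma}

\begin{proof}
Edges entering an input or leaving an output belong to no routing and can be deleted. Parallel edges can be merged. An internal vertex which violates \eqref{reduced} satisfies $d^-d^+\leq d^-+d^+$. We delete it and join each of its in-neighbours to each of its out-neighbours. This creates no cycle, loses no permutation and does not increase the number of edges. Repeating these operations gives $G'$.
\end{proof}

Until the end of section~\ref{sec4}, $G$ is a reduced network with $N(G)>0$. Let $\pi$ be uniformly distributed on the permutations realized by $G$. Given $\pi$, choose a routing $R$ of $\pi$ with probability proportional to $2^{-|R|}$, where $|\cdot|$ always counts edges. Since $R$ determines $\pi$, the Shannon entropies satisfy
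\begin{equation}\label{difference}
\log N(G)=H(R)-H(R\mid\pi).
\end{equation}
The law of $R$ is unchanged if one reverses all the edges and exchanges inputs with outputs. We call this operation \emph{reversal}.

A vertex is \emph{occupied} if it lies on a path of $R$, and \emph{vacant} otherwise. Vacant vertices are internal. Each vertex $v$ other than an output has an \emph{out-side} $v^+$, whose neighbours are the out-neighbours of $v$. Each vertex other than an input has an \emph{in-side} $v^-$, whose neighbours are the in-neighbours of $v$. A side is called occupied or vacant according to its vertex. It has \emph{type} $(j,i)$ if it has $j$ occupied and $i$ vacant neighbours. An occupied side has $j\geq1$.

Let $u$ be a vertex, other than the last one, of a path $P$ of $R$. A \emph{bypass} at $u^+$ is a directed path $B$ from $u$ to another vertex of $P$, which is not an edge of $P$ and whose interior vertices, if any, are vacant. We set
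\[
g(u^+):=\log\min\Bigl(2,\ 1+\sum_B2^{1-|B|}\Bigr),
\]
the sum being over all bypasses at $u^+$. For an occupied in-side, $g$ is defined by reversal.

\begin{lemma}\label{bypass}
One has $2H(R\mid\pi)\geq\E\sum_\sigma g(\sigma)$, where $\sigma$ runs through the occupied sides.
\end{lemma}

\begin{proof}
By reversal it suffices to bound $H(R\mid\pi)$ below by the expected sum over out-sides. Let $P_a$ be the path starting at the $a$-th input. Since conditioning does not increase entropy, the chain rule gives
\[
H(R\mid\pi)\geq\sum_aH\bigl(P_a\mid\pi,(P_b)_{b\neq a}\bigr).
\]
Fix $R$ and one of its paths $P=(v_0,\dots,v_m)$. Let $Z_a$ be the sum of $2^{m-a-|P'|}$ over all directed paths $P'$ from $v_a$ to $v_m$ which avoid the other paths of $R$. Given $\pi$ and these other paths, $P$ has probability $1/Z_0$. It is therefore enough to prove that
\[
Z_a\geq W_a:=\exp\sum_{a\leq b<m}g(v_b^+).
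\]
We use descending induction, starting from $Z_m=W_m=1$. As $G$ is acyclic, a bypass $B$ at $v_a^+$ ends at some $v_b$ with $b>a$. Since $g\leq\log2$ one has $W_{a+1}\leq2^{b-a-1}W_b$. Hence the paths beginning with $B$ contribute
\[
2^{b-a-|B|}Z_b\geq2^{1-|B|}W_{a+1}
\]
to $Z_a$. The paths beginning with the edge $v_av_{a+1}$ contribute $Z_{a+1}\geq W_{a+1}$. These families of paths are disjoint, so $Z_a\geq(1+\sum_B2^{1-|B|})W_{a+1}\geq W_a$.
\end{proof}

We turn to $H(R)$. Throughout we set
\[
\tau:=3/7.
\]

\begin{definition}\label{cost}
Fix $R$ and a side $\sigma$ of type $(j,i)$. For $t\in[0,1]$, delete independently with probability $t$ each path of $R$ which does not contain the vertex of $\sigma$, together with all its vertices. Write $\E_t$ for the expectation in this experiment. Let $Y$ be the number of surviving neighbours of $\sigma$. If $\sigma$ is an out-side, call a vacant neighbour \emph{dead} when no output can be reached from it in the surviving graph, and for an in-side use reversal. Let $X$ be the number of dead neighbours. The \emph{cost} of $\sigma$ is
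\begin{align}
c(\sigma)&:=\int_0^\tau\E_t\Bigl(\log Y-\frac iY\Bigr)dt+\int_\tau^1\E_t\log(Y-X)\,dt-g(\sigma)
&&\text{if $\sigma$ is occupied,}\label{costocc}\\
c(\sigma)&:=\int_0^\tau\E_t\Bigl(\frac{Y-i}{\max(Y,2)}\Bigr)\frac{dt}{1-t}
&&\text{if $\sigma$ is vacant.}\label{costvac}
\end{align}
\end{definition}

\begin{proposition}\label{local}
One has $2\log N(G)\leq\E\sum_\sigma c(\sigma)$, where $\sigma$ runs through all the sides.
\end{proposition}

\begin{proof}
Attach to the inputs, hence to the paths, independent uniform times in $[0,1]$, independent of $R$. We reveal the paths in increasing order of time, each one vertex by vertex from its input. Let $G_t$ be the graph obtained from $G$ by deleting the vertices of all paths with time less than $t$.

Suppose that a path with time $t$ has been revealed up to a vertex $u$ which is not an output. We predict its next vertex by the following probability law on the out-neighbours of $u$ in $G_t$.
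\begin{itemize}
\item If $t<\tau$, the probability of $v$ is proportional to $\omega(v):=1/\max(r(v),2)$, where $r(v)$ is the in-degree of $v$ in $G_t$.
\item If $t\geq\tau$, the law is uniform on those out-neighbours from which an output can be reached in $G_t$.
\end{itemize}
This law depends only on the times and on what has been revealed, and it gives positive probability to the true next vertex. Call minus the logarithm of that probability the \emph{loss} of the step. By the chain rule and the positivity of relative entropy, $H(R)$ is at most the expected total loss. We fix $R$, distribute the losses among the sides, and average over the times.

For $t\geq\tau$ the loss of a step $u\to v$ is charged to $u^+$. An occupied vertex of $G_t$ reaches an output along its own path, so the average charge is the second integral in \eqref{costocc}.

For $t<\tau$ the loss is $\log M-\log\omega(v)$, where $M=\sum_{v'}\omega(v')$ and $v'$ runs through the out-neighbours of $u$ in $G_t$. One has $\log M\leq M-1$. If $v$ is the only such neighbour, then $M\leq\frac12$ and $\log M\leq M-1-\kappa$, where $\kappa:=\log2-\frac12$. Accordingly we charge $-\log\omega(v)-1$ to $v^-$, we charge each $\omega(v')$ to the in-side of $v'$, and we charge $-\kappa$ to $u^+$ when $v$ is the only neighbour. This last charge averages to
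\begin{equation}\label{kappa}
-\kappa\int_0^\tau\Prob_t(Y=1)\,dt .
\end{equation}

Now consider an in-side $v^-$ of type $(j,i)$. Let $m_Q$ be the number of its neighbours on the path $Q$, and let $\xi_Q$ indicate that $Q$ survives in Definition~\ref{cost}, so that $Y-i=\sum_Qm_Q\xi_Q$. If $v$ is vacant, the average charge coming from $Q$ is
\[
\int_0^\tau\E_t\Bigl(\frac{m_Q}{\max(Y,2)}\Bigm|\xi_Q=1\Bigr)dt
=\int_0^\tau\E_t\Bigl(\frac{m_Q\xi_Q}{\max(Y,2)}\Bigr)\frac{dt}{1-t},
\]
and summing over $Q$ gives \eqref{costvac}. Suppose instead that $v$ lies on the path $P$. A path $Q\neq P$ with time $t$ charges $v^-$ only if $P$ comes later, which has probability $1-t$ and cancels the denominator above. Adding the charges coming from $P$ itself, for which $\xi_P=1$, we obtain
\[
\int_0^\tau\E_t\Bigl(\log\max(Y,2)-1+\frac{Y-i}{\max(Y,2)}\Bigr)dt
=\int_0^\tau\E_t\Bigl(\log Y-\frac iY\Bigr)dt+\kappa\int_0^\tau\Prob_t(Y=1)\,dt.
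\]
Here we used that $Y\geq1+i$, so that $Y=1$ forces $i=0$.

Finally we apply the same argument after reversal and add the two bounds for $H(R)$. Each side is then counted once as an out-side and once as an in-side. The last integral cancels against \eqref{kappa}, and we get $2H(R)\leq\E\sum c(\sigma)+\E\sum g(\sigma)$. The proposition follows from \eqref{difference} and Lemma~\ref{bypass}.
\end{proof}

Several neighbours of a side may lie on the same path. The following standard comparison lets us ignore this.

\begin{lemma}\label{convex}
Let $\xi_b$ be independent Bernoulli variables of mean $s$, let $m_b\geq0$ be integers with sum $m$, and let $F$ be concave on $\{0,\dots,m\}$. Then $\E F(\sum m_b\xi_b)\leq\E F(\Bin(m,s))$.
\end{lemma}

\begin{proof}
A concave function lies above its chord. Hence, among the laws on $\{0,\dots,m_b\}$ with mean $m_bs$, its expectation is smallest for the law of $m_b\xi_b$. Replace the terms $m_b\xi_b$ by independent variables $\Bin(m_b,s)$ one at a time.
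\end{proof}

\section{The cost of an occupied vertex}\label{sec3}

We introduce the constants
\[
\ell:=\frac{\log6}9=0.199084\ldots,\qquad
q:=\frac{31}{196}-\frac\ell2=0.058621\ldots,\qquad
p:=2\ell-q=0.339547\ldots
\]
In view of Proposition~\ref{local}, each edge has $2\ell$ to spend. An edge whose ends are both occupied, or both vacant, gives $\ell$ to each of its two sides. Any other edge gives $p$ to its occupied side and $q$ to its vacant side. The \emph{budget} of a side of type $(j,i)$ is thus $j\ell+ip$ if it is occupied and $jq+i\ell$ if it is vacant, and the budgets add up to $2\ell|G|$. In this section we show that an occupied side stays within its budget, even after making certain payments to its vacant neighbours.

For $Z$ of law $\Bin(j,1-t)$ we set
\begin{equation}\label{defV}
V(j,i):=\int_0^\tau\E\Bigl(\frac Z{\max(Z+i,2)}\Bigr)\frac{dt}{1-t}
=\sum_{m=1}^j\frac{\Prob(\Bin(j,\tau)\geq m)}{\max(j+i+1-m,2)}.
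\end{equation}
The equality holds because $z\Prob(Z=z)/(1-t)$ is the density of the $m$-th smallest of $j$ uniform variables, where $m=j+1-z$. For $j\geq1$ let $\widetilde Y$ have the law of $1+i+\Bin(j-1,1-t)$. The same description of its probabilities gives
\begin{equation}\label{tildeY}
\int_0^1\E\log\widetilde Y\,dt=\frac1j\log\frac{(i+j)!}{i!},\qquad
\int_0^\tau\E\Bigl(\frac i{\widetilde Y}\Bigr)dt=\frac ijV(j,i).
\end{equation}
We define, the second quantity being used only for $i\geq1$,
\begin{gather*}
S(j,i):=j\ell+ip-\frac1j\log\frac{(i+j)!}{i!}+\frac ijV(j,i),\\
I_K(j,i):=\int_\tau^1t^K\,\E\log\frac{\widetilde Y}{\widetilde Y-1}\,dt,\qquad
\Gamma_K:=\frac{\log2}{K+3}.
\end{gather*}

\begin{lemma}\label{numS}
Let $j\geq1$ and $i\geq0$. Then $S(j,i)\geq0$. If $i\geq1$, then for every integer $K\geq2$
\begin{equation}\label{SI}
\frac{S(j,i)}i+I_K(j,i)\geq\Gamma_K.
\end{equation}
\end{lemma}

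\begin{proof}
See appendix~\ref{secB}.
\end{proof}

Fix $R$. An \emph{exit path} of a vacant vertex $w$ is a directed path from $w$ whose last vertex is occupied and whose other vertices are vacant. Let $K(w)$ be the number of exit paths of $w$, and $h(w)$ the greatest number of edges in one of them. If $w^+$ has type $(j,i)$ and vacant neighbours $x_1,\dots,x_i$, then
\begin{equation}\label{recK}
K(w)=j+\sum_aK(x_a),\qquad h(w)=1+\max_ah(x_a),
\end{equation}
an empty maximum being $0$. By \eqref{reduced} one has $K(w)\geq2$. We call a function $\gamma$ on the vacant vertices \emph{admissible} if
\begin{equation}\label{admissible}
0\leq\gamma(w)\leq\min\bigl(\Gamma_{K(w)},\ 2^{-h(w)}\log2\bigr)\qquad\text{for all }w.
\end{equation}

\begin{proposition}\label{occupied}
Let $\gamma$ be admissible and let $u^+$ be an occupied out-side of type $(j,i)$. Then
\[
c(u^+)\leq j\ell+ip-\sum_w\gamma(w),
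\]
where $w$ runs through the vacant out-neighbours of $u$.
\end{proposition}

\begin{proof}
Let $P$ be the path through $u$, let $d=i+j$, and let $x=\sum_B2^{1-|B|}$ be the sum over the bypasses at $u^+$.

Assume first that $x\geq1$, so that $g(u^+)=\log2$. Since $Y\leq d$, one has
\[
c(u^+)\leq\log(d/2)\leq d/(2e)<d\ell.
\]
This suffices, because $p-\gamma(w)\geq p-\Gamma_2>0.2>\ell$.

Assume now that $x<1$. Then no bypass consists of a single edge, so the successor of $u$ is its only out-neighbour on $P$. Thus $Y=1+i+\sum_{Q\neq P}m_Q\xi_Q$ with $\sum_{Q\neq P} m_Q=j-1$, and Lemma~\ref{convex} compares $Y$ with $\widetilde Y$.

Call a vacant out-neighbour $w$ of $u$ \emph{returning} if one of its exit paths ends on $P$. In that case there is a bypass at $u^+$ which begins with $uw$ and has at most $h(w)+1$ edges. By \eqref{admissible},
\begin{equation}\label{returning}
g(u^+)=\log(1+x)\geq x\log2\geq\sum_{w\text{ returning}}\gamma(w).
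\end{equation}

If $w$ is not returning, its exit paths end on at most $K(w)$ paths of $R$, all different from $P$. Let $A_w$ be the event that all these paths are deleted. It has probability at least $t^{K(w)}$, and it implies that $w$ is dead, since outputs are occupied. Conditioning on $A_w$ sets some of the $\xi_Q$ to zero and leaves the law of the others unchanged. The function $\log(y/(y-1))$ is decreasing and convex for $y\geq 2$, so
\[
\E_t\Bigl(\mathbf 1_{A_w}\log\frac Y{Y-1}\Bigr)
\geq t^{K(w)}\,\E_t\log\frac Y{Y-1}
\geq t^{K(w)}\,\E\log\frac{\widetilde Y}{\widetilde Y-1}.
\]
For $i\geq1$, Bernoulli's inequality gives $\log(Y-X)\leq\log Y-X\log(Y/(Y-1))$, while $X=0$ for $i=0$. The functions $\log y$ and $\log y-i/y$ are concave. Hence Lemma~\ref{convex}, \eqref{tildeY} and \eqref{returning} give
\[
c(u^+)\leq j\ell+ip-S(j,i)-\sum_{w\text{ returning}}\gamma(w)-\sum_{w\text{ not returning}}I_{K(w)}(j,i).
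\]
There are at most $i$ terms in the last sum, and the result follows from Lemma~\ref{numS} and \eqref{admissible}.
\end{proof}

\section{The cost of a vacant vertex}\label{sec4}

On the non-negative integers, the function $z/\max(z+i,2)$ equals $z/(z+i)$ if $i\geq1$ and $\min(z/2,1)$ if $i=0$. It is concave in both cases. By Lemma~\ref{convex}, a vacant side $\sigma$ of type $(j,i)$ therefore satisfies
\begin{equation}\label{defD}
c(\sigma)\leq V(j,i)=jq+i\ell+D(j,i),\qquad D(j,i):=V(j,i)-jq-i\ell.
\end{equation}
We call $D(\sigma):=D(j,i)$ the \emph{deficit} of $\sigma$. A vacant side with only two neighbours will pass a fixed amount $\beta$ to the other side of its vertex, so we also set
\[
\beta:=0.043,\qquad D'(j,i):=D(j,i)+\beta\,\mathbf 1_{\{i+j=2\}}.
\]

\begin{lemma}\label{numD}
\begin{enumerate}
\item[(i)] For all $i,j\geq0$ one has $D(j,i)\leq0.56-0.0586\,j-i\ell$.
\item[(ii)] For $j=2,3,4,5$, the deficit $D(j,0)$ is at most $0.3114$, $0.3315$, $0.3038$, $0.2577$ respectively.
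\item[(iii)] For $j\geq1$ one has $D'(j,1)\leq\min\bigl(0,\ 0.03\,(3.5-j)\bigr)$.
\item[(iv)] For $j\geq0$ one has $D'(j,2)\leq-0.285$, and $D'(j,i)\leq-0.175\,i$ if $i\geq3$.
\end{enumerate}
\end{lemma}

\begin{proof}
See appendix~\ref{secA}.
\end{proof}

\begin{remark}
The constants are essentially forced by the crossbars of sizes $3$ and $4$. When two paths cross a copy of $K_{3,3}$, all its sides have type $(2,1)$, and $q$ is chosen so that $S(2,1)=D(2,1)=0$. When three paths cross a copy of $K_{4,4}$ the sides have type $(3,1)$, and the conditions $S(3,1)\geq0\geq D(3,1)$ confine $\tau$ to a short interval containing $3/7$.
\end{remark}

Only sides without vacant neighbours have a positive deficit. We show that the payments of Proposition~\ref{occupied} cover these deficits. For a vacant vertex $w$, let $(j^\pm(w),i^\pm(w))$ be the type of $w^\pm$.

\begin{proposition}\label{discharge}
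For every routing $R$ there are functions $\gamma^+$ and $\gamma^-$, admissible for $G$ and for its reversal respectively, such that
\begin{equation}\label{covered}
\sum_{w\ \mathrm{vacant}}\bigl(D(w^+)+D(w^-)\bigr)
\leq\sum_{w\ \mathrm{vacant}}\bigl(j^-(w)\gamma^+(w)+j^+(w)\gamma^-(w)\bigr).
\end{equation}
\end{proposition}

\begin{proof}
Call a vacant vertex \emph{isolated} if it has no vacant neighbour on either side. For such a vertex, with $a=d^-(w)$ and $b=d^+(w)$, we take $\gamma^+(w)=\Gamma_b$ and $\gamma^-(w)=\Gamma_a$. These values satisfy \eqref{admissible}, since $h(w)=1$. The contribution of $w$ to the right side of \eqref{covered} is
\[
\Bigl(\frac a{b+3}+\frac b{a+3}\Bigr)\log2.
\]
By the Cauchy--Schwarz inequality the bracket is at least $2(a+b)/(a+b+6)$. If $a+b\geq6$, the contribution is thus at least $\log2>2\cdot0.3315$. Otherwise $\{a,b\}=\{2,3\}$ by \eqref{reduced}, and it equals $\frac{14}{15}\log2>0.3114+0.3315$. In both cases it exceeds $D(w^+)+D(w^-)$, by Lemma~\ref{numD}~(i) and~(ii).

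On the other vacant vertices we construct $\gamma=\gamma^+$ together with a function $\phi$, with values in $[0,0.175]$, such that
\begin{equation}\label{flow}
\Delta(w):=D'(w^+)+\sum_x\phi(x)\ \leq\ j^-(w)\gamma(w)+i^-(w)\phi(w)+\beta\,\mathbf 1_{\{d^-(w)=2\}}.
\end{equation}
Here $x$ runs through the vacant out-neighbours of $w$, which we call its \emph{children}. In words, $w$ takes $\gamma(w)$ from each occupied in-neighbour and $\phi(w)$ from each vacant one.

First let $w$ have no child, and let $j=d^+(w)=K(w)$. We set
\[
\gamma(w):=\Gamma_j,\qquad\phi(w):=\min\bigl(0.175,\ 0.03\max(9.5-j,0)\bigr).
\]
As $w$ is not isolated, $i^-(w)\geq1$. If $j=2$, then $d^-(w)\geq3$, and the right side of \eqref{flow} is at least $0.175+2\Gamma_2>0.45>D'(2,0)$. If $j\geq10$, the left side is negative. For $3\leq j\leq9$, let $\mu=\min(\gamma(w),\phi(w))$. Whether $d^-(w)=2$ or $d^-(w)\geq3$, the right side is at least $\phi(w)+\mu+\min(\mu,\beta)$, and Lemma~\ref{numD} gives the following comparison.
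\[
\begin{array}{c|ccccccc}
j&3&4&5&6&7&8&9\\\hline
\text{left side}\leq&0.3315&0.3038&0.2577&0.2084&0.1498&0.0912&0.0326\\
\text{right side}\geq&0.3335&0.3070&0.2646&0.2250&0.1873&0.1330&0.0450
\end{array}
\]

The vertices with children are treated in reverse topological order, by setting
\[
\gamma(w)=\phi(w):=\max\Bigl(0,\ \frac{\Delta(w)}3,\ \frac{\Delta(w)-\beta}2\Bigr).
\]
Then \eqref{flow} holds because $d^-(w)\geq2$. We prove by induction that these vertices satisfy \eqref{admissible} and $\gamma(w)\leq0.066$. We may assume that $\Delta(w)>0$. Let $(j,i)$ be the type of $w^+$. Since $\phi\leq0.175<\ell$ on the children, Lemma~\ref{numD}~(i) and~(iv) give $j\leq9$ and $i\leq2$. Three cases remain.

\emph{Case 1: $i=1$, and the child $x$ has no child.} By Lemma~\ref{numD}~(iii) one has $\phi(x)>0$. The same inequality and the relation $K(w)=j+K(x)$ give
\[
\Delta(w)\leq\min\bigl(0.175,\ 0.03\,(13-K(w))\bigr).
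\]
Hence $K(w)\leq12$ and $\gamma(w)\leq0.066<\Gamma_7$. If $K(w)=8$, then $\gamma(w)\leq0.0535<\Gamma_8$. If $K(w)\geq9$, then $\gamma(w)\leq0.04<\Gamma_{12}$. As $h(w)=2$ and $0.066<\frac14\log2$, \eqref{admissible} follows.

\emph{Case 2: $i=1$, and the child $x$ has a child.} Then $\Delta(w)\leq\gamma(x)\leq0.066<3\beta$, so $\gamma(w)\leq\gamma(x)/3$. By \eqref{recK} one has $h(w)=h(x)+1$ and $K(w)+3\leq K(x)+12\leq3(K(x)+3)$. Thus \eqref{admissible} passes from $x$ to $w$.

\emph{Case 3: $i=2$.} Since $0.175+0.066<0.285$, both children have $\phi>0.066$. So they have no children, and $K\leq9$ for each of them. Hence $h(w)=2$, $K(w)\leq27$ and $\Delta(w)\leq0.065$. This gives $\gamma(w)<0.022<\Gamma_{27}$, and the induction is complete.

When \eqref{flow} is summed over the non-isolated vacant vertices, the terms in $\phi$ cancel, since each edge between vacant vertices appears once on each side. We construct $\gamma^-$ by reversal and add the two resulting inequalities. The terms in $\beta$ then cancel as well, and we obtain \eqref{covered}.
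\end{proof}

The lower bound is now a matter of adding up.

\begin{theorem}\label{lower}
Every network satisfies $N(G)\leq6^{|G|/9}$. In particular $f(n)\geq9\log_6n!$.
\end{theorem}

\begin{proof}
By Lemma~\ref{reduce} we may assume that $G$ is reduced, and we may assume that $N(G)>0$. Fix $R$ and take $\gamma^\pm$ from Proposition~\ref{discharge}. Apply Proposition~\ref{occupied} to the occupied out-sides with $\gamma^+$ and, by reversal, to the occupied in-sides with $\gamma^-$. The total amount subtracted from their budgets is the right side of \eqref{covered}. By \eqref{defD}, the vacant sides exceed their budgets in total by at most the left side of \eqref{covered}. Hence $\sum_\sigma c(\sigma)\leq2\ell|G|$ for every $R$, and Proposition~\ref{local} gives $\log N(G)\leq\ell|G|$.
\end{proof}

A disjoint union of $a$ copies of $K_{3,3}$ has $9a$ edges and realizes $6^a$ permutations, so Theorem~\ref{ineqintro} is proved.

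\begin{remark}
For $n=2,3,4,5$ one has $\lceil9\log_6n!\rceil=n^2$, so the crossbar is an optimal connector in these cases.
\end{remark}

\section{Optimal connectors}\label{sec5}

In this section we show that the bound of Theorem~\ref{lower} is asymptotically attained by connectors. We fix $\varepsilon\in(0,1)$. Three known results will be used.
\begin{enumerate}
\item[(a)] There are $s$-connectors with $O(s\log s)$ edges for $s\geq 2$ \cite{Be65}.
\item[(b)] There are \emph{superconcentrators} with $O(k)$ edges \cite{Va}. These are networks with $k$ inputs of in-degree $0$ and $k$ outputs of out-degree $0$, in which any set of inputs is joined to any set of as many outputs, in some order, by vertex-disjoint paths.
\item[(c)] If $A\subset S_k$ is non-empty and $s\geq0$, the proportion of permutations which differ from every element of $A$ in at least $s$ places is at most $(k!/\#A)\exp(-s^2/16k)$. This is the form of Maurey's inequality \cite{Ma} which follows from \cite[Theorem~5.1]{Ta}.
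\end{enumerate}

\subsection{Random crossbars}

\begin{lemma}\label{many}
Let $m=\lceil(1+\varepsilon)k\log_6k\rceil$. There is a network with $k$ inputs and $9m+k$ edges which realizes at least $k!\,e^{-o(k)}$ permutations as $k\to\infty$.
\end{lemma}

\begin{proof}
Let $T_1,\dots,T_m$ be independent uniform three-element subsets of $\{1,\dots,k\}$, and let $A=\Sym(T_1)\cdots\Sym(T_m)\subset S_k$. Placing one crossbar for each $T_a$ in succession on $k$ lines, and ending each line by an edge to an output, gives a network with $9m+k$ edges which realizes $A$.

Let $\nu$ be the law of a product of independent uniform elements of the groups $\Sym(T_a)$. For a partition $\lambda$ of $k$, let $d_\lambda$ be the dimension of the corresponding irreducible representation, and let $\Pi_a$ be the orthogonal projection onto its $\Sym(T_a)$-invariant vectors. The Cauchy--Schwarz inequality and Plancherel's formula give
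\[
\frac{k!}{\#A}\leq k!\sum_\pi\nu(\pi)^2=\sum_\lambda d_\lambda\operatorname{tr}(\Pi_1\cdots\Pi_m\Pi_m\cdots\Pi_1).
\]
By Schur's lemma $\E\Pi_a$ is a scalar $r_\lambda\in[0,1]$, so the right side has expectation $\sum_\lambda d_\lambda^2r_\lambda^m$. There are $e^{o(k)}$ partitions. It therefore suffices to show that $d_\lambda^2r_\lambda^m\leq e^{o(k)}$ uniformly in $\lambda$.

Let $c$ run through the contents (column minus row) of the cells of $\lambda$. By the classical formulas of Frobenius (see \cite{In}), the sum of all transpositions acts by $\sum c$, and the sum of all $3$-cycles acts by $\sum c^2-\binom k2$. Hence
\[
r_\lambda=\frac16+\frac{\sum c}{k(k-1)}+\frac{\sum c^2-\binom k2}{k(k-1)(k-2)}
=\frac16+\frac1k\sum\Bigl(\frac ck+\frac{c^2}{k^2}\Bigr)+O\Bigl(\frac1k\Bigr).
\]
Cells of negative content make no positive contribution to the last sum, so a row of length $\lambda_a=x_ak$ contributes at most $x_a^2/2+x_a^3/3$ to $r_\lambda$. With $y=(\sum x_a^2)^{1/2}\leq1$ we get $6r_\lambda\leq1+3y^2+2y^3+O(1/k)$.

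The function $F(y)=6^y-1-3y^2-2y^3$ is non-negative on $[0,1]$. Indeed, its fourth derivative is positive, so it has at most four real zeros. It vanishes at $0$ and $1$, satisfies $F'(0)>0>F'(1)$, and tends to $+\infty$ in both directions, so its other two zeros lie outside $[0,1]$. Consequently
\[
r_\lambda^m\leq k^{O(1)}\,k^{-(1+\varepsilon)(1-y)k}.
\]

Fix $\eta\in(0,1)$ with $(1+\varepsilon/2)(1-\eta)\geq1$. Call a row \emph{long} if $x_a\geq\eta^2$, and let $bk$ be the number of cells in the other rows. Then $y^2\leq(1-b)^2+\eta^2b\leq(1-b+\eta b)^2$, whence $b\leq(1+\varepsilon/2)(1-y)$. Let $M$ be the number of ways of distributing $1,\dots,k$ among the long rows and the rest of the diagram, with the prescribed sizes. Counting standard tableaux gives $d_\lambda\leq M\sqrt{(bk)!}$, and so
\[
d_\lambda^2r_\lambda^m\leq k^{O(1)}M^2k^{-\varepsilon(1-y)k/2}.
\]
One has $M\leq C^k$ with $C=1+\eta^{-2}$. If $1-y\geq(\log k)^{-1/2}$, the right side is therefore at most $1$ for large $k$. Otherwise $x_1\geq y^2=1-o(1)$, and $M\leq\binom k{\lambda_1}C^{k-\lambda_1}=e^{o(k)}$.
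\end{proof}

\subsection{The missing permutations}

\begin{proposition}\label{almost}
For all large $k$ there is a network with $k$ inputs and at most $(9+O(\varepsilon))k\log_6k$ edges which realizes all permutations except a proportion of at most $\exp(-\varepsilon^2k/17)$. The implied constant is absolute.
\end{proposition}

\begin{proof}
Let $s=\lceil\varepsilon k\rceil$. Take two superconcentrators with $k$ inputs, and link $s$ outputs of the first to $s$ inputs of the second through an $s$-connector. Add a direct edge from each input of the first to the corresponding output of the second. The resulting network has $O(k+s\log s)$ edges. It realizes every permutation which moves at most $s$ points: a set of $s$ points containing the moved ones is sent through the connector, and the other points use the direct edges. We place this network after the one of Lemma~\ref{many} and apply~(c).
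\end{proof}

The exceptional permutations are removed by a Clos network with a few spare middle blocks. Its routing is the Slepian--Duguid argument (see \cite{Be65}).

\begin{theorem}\label{main}
One has $f(n)=(9+o(1))\,n\log_6n$.
\end{theorem}

\begin{proof}
The lower bound follows from Theorem~\ref{lower} and Stirling's formula. For the upper bound let
\[
r=\lceil(\log n)^3\rceil,\qquad b=\lceil(\log n)^2\rceil,\qquad k=\lceil n/r\rceil.
\]
Take $r+b$ copies of the network of Proposition~\ref{almost}, and relabel the outputs of each copy by an independent uniform permutation. The probability that some element of $S_k$ is missed by at least $b$ copies is at most
\[
k!\,2^{r+b}\exp(-\varepsilon^2kb/17),
\]
which is less than $1$ for large $n$. We fix labellings for which every permutation is missed by fewer than $b$ copies.

In front of the copies we place $k$ connectors with $r+b$ inputs each, identifying the $c$-th output of the $a$-th connector with the $a$-th input of the $c$-th copy. We place $k$ more connectors symmetrically behind the copies. As terminals we retain $r$ inputs of each front connector and $r$ outputs of each rear connector.

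A bijection between these terminals defines an $r$-regular bipartite multigraph on the front and rear connectors. By K\H onig's theorem it splits into $r$ perfect matchings, that is, into $r$ elements of $S_k$. We assign them one after the other to distinct copies which realize them. This is possible, since at each step fewer than $r$ copies are taken and fewer than $b$ are unsuitable. The front and rear connectors then bring each path to and from its copy. Thus we have an $rk$-connector, and by forgetting $rk-n$ inputs and outputs an $n$-connector. By~(a) its size is at most
\[
(r+b)(9+O(\varepsilon))k\log_6k+O(kr\log r)=(9+O(\varepsilon)+o(1))\,n\log_6n.
\]
Since $\varepsilon$ is arbitrary, the theorem follows, and with it Theorem~\ref{mainintro}.
\end{proof}

\appendix

\section{The function $D(j,i)$}\label{secA}

We prove Lemma~\ref{numD}. The expectation in \eqref{defV} is at most $1$, so $V(j,i)\leq\log\frac74<0.56$. As $q>0.0586$, this gives~(i).

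The function $V(j,i)$ is non-increasing in $i$. It is also concave in $j$. Indeed, if $F$ is concave and $Z_j$ has law $\Bin(j,s)$, then $\E F(Z_{j+1})-\E F(Z_j)=s\,\E\bigl(F(Z_j+1)-F(Z_j)\bigr)$ is non-increasing in $j$.

To evaluate \eqref{defV} we use the following values of $7^j\,\Prob(\Bin(j,\tau)\geq m)$, for $m=1,\dots,j$ and $j=1,\dots,5$:
\[
(3),\quad(33,9),\quad(279,135,27),\quad(2145,1377,513,81),\quad(15783,11943,6183,1863,243).
\]
In particular $V(2,1)=31/98$, so that $D(2,1)=0$ exactly. Rounded to five decimals, the values of $D(j,i)$ are as follows.
\[
\begin{array}{c|rrrrrr}
&j=0&j=1&j=2&j=3&j=4&j=5\\\hline
i=0&&&0.31133&0.33143&0.30373&0.25764\\
i=1&&-0.04342&0&-0.00104&-0.02343&-0.05741\\
i=2&-0.39817&-0.31393&-0.28582&-0.28671&&\\
i=3&-0.59725&-0.54873&-0.53388&-0.53915&&
\end{array}
\]
The first row gives~(ii). The second row gives~(iii) for $j\leq5$. Since $D(5,1)-D(4,1)<-0.03$, concavity extends~(iii) to all $j$. Again by concavity, $D(j,2)$ and $D(j,3)$ are largest at $j=2$. Together with $D'(0,2)<-0.35$ this gives the first part of~(iv). Finally, for $i\geq3$,
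\[
D(j,i)\leq D(j,3)-(i-3)\ell\leq-0.533-(i-3)\ell\leq-0.175\,i.
\]

\section{The function $S(j,i)$}\label{secB}

We prove Lemma~\ref{numS}. For $i=0$ the claim is $\log j!\leq j^2\ell$. This is checked directly for $j\leq4$, and it follows by induction for larger $j$ because $\log j\leq(2j-1)\ell$ for $j\geq5$. From now on $i\geq1$, $d=i+j$ and $K\geq2$.

\subsection{A lower bound for $I_K(j,i)$}

Let $L(x):=\log(1+1/x)$ and $a_K:=\int_\tau^1t^Kdt=(1-\tau^{K+1})/(K+1)$. For the probability density $t^K/a_K$ on $[\tau,1]$, the mean of $1-t$ is at most $1/(K+2)$, which is its value when $\tau$ is replaced by $0$. As $L$ is convex and decreasing, Jensen's inequality gives
\begin{equation}\label{jensen}
I_K(j,i)\geq a_K\,L\Bigl(i+\frac{j-1}{K+2}\Bigr).
\end{equation}

\subsection{The types $(1,1)$, $(2,1)$ and $(3,1)$}

One has $S(1,1)>0.059$, $S(2,1)=0$ and $S(3,1)>0.002$. Moreover
\[
L\Bigl(1+\frac2{K+2}\Bigr)=\log2-\log\frac{K+4}{K+3}\geq\log2-\frac1{K+3}\geq\Bigl(K+\frac32\Bigr)\Gamma_K .
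\]
Since $(K+\frac32)\tau^{K+1}\leq\frac12$ for $K\geq2$, one has $(K+\frac32)a_K\geq1$. Thus \eqref{jensen} gives $I_K(j,1)\geq\Gamma_K$ for $j\leq3$, which proves \eqref{SI} for these types.

\subsection{The remaining types}

We first note that
\begin{equation}\label{linear}
\Gamma_K\leq0.35\,a_K+0.0312\qquad(K\geq2).
\end{equation}
For $K=2$ the two sides are $0.13862\ldots$ and $0.13868\ldots$, and for $K=3$ they are $0.11552\ldots$ and $0.11574\ldots$. For $K\geq4$ one has $0.35\,a_K\geq0.343/(K+1)$. The function $\Gamma_K-0.343/(K+1)$ is decreasing for $K\geq4$, because $(7/5)^2<(\log2)/0.343$, and its value at $4$ is less than $0.0305$.

Since $a_K\leq a_2<0.3071$, the inequalities \eqref{jensen} and \eqref{linear} give $\Gamma_K-I_K(j,i)\leq T(j,i)$, where
\[
T(j,i):=0.0312+0.3071\max\Bigl(0,\ 0.35-L\Bigl(i+\frac{j-1}4\Bigr)\Bigr).
\]
It remains to prove that $S(j,i)/i\geq T(j,i)$, which also gives $S(j,i)\geq0$. We shall use the bounds
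\begin{equation}\label{crude}
\frac{V(j,i)}j\geq\frac\tau d,\qquad T(j,i)\leq0.1387-\frac{0.3071}d\qquad(d\geq3),
\end{equation}
which follow from $\widetilde Y\leq d$ and $L(d-1)\geq1/d$.

For $d\leq5$, the values of $V$ obtained in appendix~\ref{secA} give
\[
\begin{array}{c|ccccccc}
(j,i)&(1,2)&(2,2)&(1,3)&(4,1)&(3,2)&(2,3)&(1,4)\\\hline
S/i\geq&0.0326&0.0321&0.0509&0.0415&0.0515&0.0632&0.0726\\
T\leq&0.0312&0.0312&0.0504&0.0312&0.0354&0.0564&0.0702
\end{array}
\]
For $d=6$ the first bound in \eqref{crude} is enough:
\[
\begin{array}{c|ccccc}
(j,i)&(5,1)&(4,2)&(3,3)&(2,4)&(1,5)\\\hline
S/i\geq&0.0905&0.0733&0.0781&0.0853&0.0924\\
T\leq&0.0312&0.0435&0.0616&0.0738&0.0827
\end{array}
\]
For $d=7$ and $i=1,\dots,6$, the same bound shows that $S/i$ is at least $0.174$, $0.115$, $0.105$, $0.104$, $0.106$, $0.109$ respectively, while $T<0.095$ by \eqref{crude}.

Finally let $d\geq8$. The concavity of the logarithm and the inequality $\log y\leq y/e$ give
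\[
\frac1j\log\frac{d!}{i!}\leq\log\frac{d+i+1}2\leq\log\frac d4+\frac2e\Bigl(1+\frac{i+1}d\Bigr).
\]
One has $p-0.1387>\ell$ and $\tau+0.3071>2/e-0.001$. Hence \eqref{crude} gives
\[
S(j,i)-i\,T(j,i)\geq d\ell-\log\frac d4-\frac2e\Bigl(1+\frac1d\Bigr)-0.001.
\]
The right side exceeds $0.07$ at $d=8$, and it increases with $d$ because $\ell>1/8$. This completes the proof of Lemma~\ref{numS}.

\begin{thebibliography}{99}

\bibitem{Be64} V.~E. Bene\v s, \emph{Optimal rearrangeable multistage connecting networks}, Bell System Tech. J. \textbf{43} (1964), 1641--1656.

\bibitem{Be65} V.~E. Bene\v s, \emph{Mathematical Theory of Connecting Networks and Telephone Traffic}, Academic Press, New York, 1965.

\bibitem{Br} L.~M. Br\'egman, \emph{Some properties of nonnegative matrices and their permanents}, Soviet Math. Dokl. \textbf{14} (1973), 945--949.

\bibitem{Cl} C. Clos, \emph{A study of non-blocking switching networks}, Bell System Tech. J. \textbf{32} (1953), 406--424.

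\bibitem{DS} P. Diaconis and M. Shahshahani, \emph{Generating a random permutation with random transpositions}, Z. Wahrsch. Verw. Gebiete \textbf{57} (1981), 159--179.

\bibitem{Hu} M. Huber, \emph{Exact sampling from perfect matchings of dense regular bipartite graphs}, Algorithmica \textbf{44} (2006), 183--193.

\bibitem{In} R.~E. Ingram, \emph{Some characters of the symmetric group}, Proc. Amer. Math. Soc. \textbf{1} (1950), 358--369.

\bibitem{LL} N. Linial and Z. Luria, \emph{An upper bound on the number of high-dimensional permutations}, Combinatorica \textbf{34} (2014), 471--486.

\bibitem{Ma} B. Maurey, \emph{Construction de suites sym\'etriques}, C. R. Acad. Sci. Paris S\'er. A \textbf{288} (1979), 679--681.

\bibitem{Pi} N. Pippenger, \emph{A new lower bound for the number of switches in rearrangeable networks}, SIAM J. Algebraic Discrete Methods \textbf{1} (1980), 164--167.

\bibitem{PV} N. Pippenger and L.~G. Valiant, \emph{Shifting graphs and their applications}, J. ACM \textbf{23} (1976), 423--432.

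\bibitem{Ra} J. Radhakrishnan, \emph{An entropy proof of Bregman's theorem}, J. Combin. Theory Ser. A \textbf{77} (1997), 161--164.

\bibitem{Sh} C.~E. Shannon, \emph{Memory requirements in a telephone exchange}, Bell System Tech. J. \textbf{29} (1950), 343--349.

\bibitem{Ta} M. Talagrand, \emph{Concentration of measure and isoperimetric inequalities in product spaces}, Publ. Math. IH\'ES \textbf{81} (1995), 73--205.

\bibitem{Va} L.~G. Valiant, \emph{Graph-theoretic properties in computational complexity}, J. Comput. System Sci. \textbf{13} (1976), 278--285.

\end{thebibliography}

\end{document}
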